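\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
\begin{document}
\title[Nonzero spectra]{The nonzero spectra of\\ completely positive maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the lists of complex numbers that occur as the nonzero spectrum, counted with multiplicity, of a unital completely positive map on a matrix algebra, or equivalently of a quantum channel. A list comes from a {\em primitive} map iff $1$ is a simple, strictly dominant member and all of its power sums are nonnegative; in that case any real Jordan structure can be prescribed as well. This is the noncommutative counterpart of the Boyle--Handelman theorem, and it closes the gap between the necessary and the sufficient conditions of Wolf and P\'erez-Garc\'ia.

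In general, the list must be assembled from a square array of lists whose power sums form positive semidefinite matrices. For example, $\{1,1,-t,-t,-t\}$, $0<t<1$, is the nonzero spectrum of a quantum channel iff $t\leq(\sqrt5-1)/2$, whereas the threshold for stochastic matrices is $1/2$.
\end{abstract}
\maketitle

\section{Introduction}

All Hilbert spaces in this paper are finite-dimensional, and a {\em UCP map} is a unital completely positive map of some $\B(V)$ into itself. Quantum channels are the adjoints of UCP maps under the trace pairing, so the two classes have the same spectra. A {\em list} is a finite multiset of nonzero complex numbers. The {\em nonzero spectrum} $\sigma^\times(T)$ of a linear operator is the list of its nonzero eigenvalues, with their algebraic multiplicities. We write $s_k(\Lambda)=\sum_{\lambda\in\Lambda}\lambda^k$ for the power sums of a list.

The commutative analogues of UCP maps are the stochastic matrices. It is notoriously hard to describe their spectra in a given dimension, but the problem has a clean answer if zero eigenvalues are disregarded. Boyle and Handelman \cite{BH91} proved that $\Lambda$ is the nonzero spectrum of a primitive stochastic matrix iff
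\begin{enumerate}
\item[(a)] $1$ occurs once in $\Lambda$, and the other members have modulus less than $1$;
\item[(b)] $s_k(\Lambda)\geq0$ for every $k\geq1$;
\item[(c)] if $s_k(\Lambda)>0$, then $s_{kl}(\Lambda)>0$ for every $l\geq1$.
\end{enumerate}
That settles the problem for all stochastic matrices, because the periodic case reduces to the primitive one, and the spectrum of a reducible matrix is the union of the spectra of its irreducible blocks.

The corresponding problem for quantum channels was taken up by Wolf and P\'erez-Garc\'ia \cite{WP}. They solved it for qubits, for spectra without multiplicities, and for channels of full Kraus rank. For primitive channels they showed that (a) and (b) are necessary, and they deduced from \cite{BH91} that (a), (b) and (c) are sufficient (\cite{WP}, Theorem 4). They also found a primitive channel that violates (c). This left open what should take the place of (c). A second difficulty appears for reducible maps, which have eigenvalues that belong to {\em pairs} of irreducible blocks, so that the general case does not follow from the irreducible one. There are later restrictions on the spectrum in a fixed dimension, such as \cite{ECKM}, but we know of no further progress on either question.

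We resolve both. Condition (c) can be deleted outright (Theorem \ref{T:irr}), and the nonzero spectra of arbitrary UCP maps are characterized by a matrix version of (b) (Theorem \ref{T:gen}). These results rest on an existence theorem which prescribes the spectra of all pairs of blocks at once (Theorem \ref{T:real}). For primitive maps we also determine the possible Jordan forms (Theorem \ref{T:jor}).

The proofs do not use the Boyle--Handelman theorem, but they owe something to later work on it. The use of polynomial matrices, and the idea of dividing the desired characteristic polynomial by an approximation so as to leave a series with coefficients of one sign, come from Kim, Ormes and Roush \cite{KOR}; see also \cite{Laf}. We realize the tail of such a series by a device familiar in positive linear systems \cite{BF}. The necessary conditions come from the canonical form of matrix product states \cite{PVWC,DCSP}. What removes condition (c) is the elementary Lemma \ref{L:exp}: characteristic polynomials of completely positive maps approximate the exponential function with contact of arbitrarily high order at the origin.

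\section{Admissible arrays}\label{S:ad}

In this section we state the characterizations and reduce them to a single existence assertion. Near $z=0$ one has
\begin{equation}\label{E:f}
f_\Lambda(z):=\prod_{\lambda\in\Lambda}(1-\lambda z)=\exp\Big(-\sum_{k\geq1}s_k(\Lambda)\frac{z^k}{k}\Big),
\end{equation}
so $\sigma^\times(T)=\Lambda$ iff $\det(1-zT)=f_\Lambda(z)$, iff $\tr T^k=s_k(\Lambda)$ for all $k\geq1$.

A completely positive (CP) map $L(x)=\sum_\mu a_\mu xa_\mu^*$ is {\em irreducible} if it is nonzero and its Kraus operators $a_\mu$ have no nontrivial common invariant subspace. Note that for $x\geq0$, the invariant subspace generated by the range of $x$ is spanned by the ranges of $x,L(x),L^2(x),\dots$. An irreducible UCP map is {\em primitive} if it has no eigenvalue of modulus one other than $1$. We require the following part of Perron--Frobenius theory (\cite{EH}, Section 2).

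\begin{enumerate}
\item[(PF)] {\em The spectral radius $r$ of a CP map $L$ is an eigenvalue. If $L$ is irreducible, then $r>0$ and the eigenspace for $r$ is spanned by an invertible positive operator $h$. The same then holds for the adjoint of $L$.}
\end{enumerate}
In the irreducible case the operators $r^{-1/2}h^{-1/2}a_\mu h^{1/2}$ define a UCP map similar to $r^{-1}L$, which we call the {\em normalization} of $L$.

A {\em graded} space is an orthogonal sum $V=V_1\oplus\cdots\oplus V_n$ of nonzero subspaces, with projections $e_1,\dots,e_n$. We put $x^{ij}=e_ixe_j$ for $x\in\B(V)$. A CP map is {\em graded} if its Kraus operators intertwine the $e_i$. A graded map $L$ on $\B(V)$ leaves each space $e_i\B(V)e_j$ invariant, and we call the restriction $L^{ij}$ a {\em corner} of $L$. The map $x\mapsto axb^*$ has trace $\tr a\,\overline{\tr b}$. Hence, writing $a_w$ for the product of Kraus operators along a word $w$, we have
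\begin{equation}\label{E:gram}
\tr\,(L^{ij})^k=\sum_{|w|=k}\tr(a_we_i)\,\overline{\tr(a_we_j)}.
\end{equation}
For each $k$ these numbers form a Gram matrix.

\begin{defn}\label{D:adm}
An $n\times n$ array of lists $(\Lambda_{ij})$ is {\em admissible}, with periods $p_1,\dots,p_n\geq1$, if the following conditions hold.
\begin{enumerate}
\item[(A1)] $\Lambda_{ii}$ lies in the closed unit disk and is invariant under multiplication by the $p_i$th roots of unity. These roots occur once each, and they are its only members of modulus one.
\item[(A2)] For $i\neq j$, the (possibly empty) list $\Lambda_{ij}$ lies in the open unit disk.
\item[(A3)] For every $k\geq1$, the matrix $G(k)=(s_k(\Lambda_{ij}))$ is positive semidefinite.
\end{enumerate}
\end{defn}

Here is the existence assertion. Its proof occupies Sections \ref{S:po}--\ref{S:fb}.

\begin{thm}\label{T:real}
For every admissible array $(\Lambda_{ij})$ there is a graded UCP map $L$, with irreducible diagonal corners, such that $\sigma^\times(L^{ij})=\Lambda_{ij}$ for all $i,j$.
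\end{thm}

\begin{thm}\label{T:irr}
A list $\Lambda$ is the nonzero spectrum of an irreducible UCP map iff it satisfies {\rm(A1)} for some period and $s_k(\Lambda)\geq0$ for all $k\geq1$. In particular, it is the nonzero spectrum of a primitive UCP map iff it satisfies {\rm(a)} and {\rm(b)}.
\end{thm}

In the next statement, a product of lists means the list of all products, and unions are taken with multiplicity.

\begin{thm}\label{T:gen}
A list $\Lambda$ is the nonzero spectrum of a UCP map iff there are an admissible array $(\Lambda_{ij})$ and nonempty lists $C_1,\dots,C_n$, the largest modulus occurring in $C_1\cup\cdots\cup C_n$ being $1$, such that
\begin{equation}\label{E:dec}
\Lambda=\bigcup_{i,j=1}^n C_i\,\overline{C_j}\,\Lambda_{ij}.
\end{equation}
\end{thm}

Necessity depends on a known lemma (see \cite{EH,DCSP}), whose short proof we include.

\begin{lem}\label{L:per}
Let $(a_\mu)$ and $(b_\mu)$ be Kraus operators, with a common index set, for irreducible UCP maps $L$ and $L'$. Then $T(x)=\sum_\mu a_\mu xb_\mu^*$ is a contraction. If $T(x)=\zeta x$ with $x\neq0$ and $|\zeta|=1$, then $x$ is a multiple of a unitary and $a_\mu x=\zeta xb_\mu$ for all $\mu$. Moreover, $\sigma^\times(L)$ satisfies {\rm(A1)}.
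\end{lem}

\begin{proof}
The rows $(a_\mu)$ and $(b_\mu)$ are coisometries, so $\|T\|\leq1$. Given an eigenvector $x$ as above, we have
$$
\sum_\mu(a_\mu x-\zeta xb_\mu)(a_\mu x-\zeta xb_\mu)^*=L(xx^*)-xx^*.
$$
By (PF), $L$ has a faithful invariant state, and applying it shows that both sides vanish. Thus $xx^*$ is a nonzero scalar. The kernel of $x$ is invariant under the $b_\mu$, hence trivial, and $x$ is a multiple of a unitary.

Now take $b_\mu=a_\mu$. Then $L(xy)=\zeta xL(y)$ for all $y$, so $L$ is similar to $\zeta L$ for every eigenvalue $\zeta$ of modulus one. These eigenvalues therefore form a finite group that preserves $\sigma^\times(L)$, and each has the same multiplicity as $1$. That multiplicity is one, by (PF) and because a contraction has no nontrivial Jordan block on the unit circle.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:irr} and \ref{T:gen}, assuming Theorem \ref{T:real}]
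Theorem \ref{T:irr} follows from Lemma \ref{L:per}, formula (\ref{E:gram}), and the case $n=1$ of Theorem \ref{T:real}.

For necessity in Theorem \ref{T:gen}, let $L$ be a UCP map. A composition series puts its Kraus operators $a_\mu$ into block triangular form, so that each family of diagonal blocks is either zero or irreducible. Normalize the irreducible ones. Call two normalized families equivalent if one is unitarily equivalent to a unimodular multiple of the other, and choose representatives $(a_{\mu,1}),\dots,(a_{\mu,n})$ of the classes. Every nonzero family of diagonal blocks is similar to $(c\,a_{\mu,i})$ for some $i$ and some $c\neq0$. Let $C_i$ be the list of the scalars so attached to $i$. Then
\begin{equation}\label{E:word}
\tr a_w=\sum_i s_k(C_i)\tr a_{w,i},\qquad |w|=k\geq1.
\end{equation}
Let $\Lambda_{ij}$ be the nonzero spectrum of $x\mapsto\sum_\mu a_{\mu,i}xa_{\mu,j}^*$. This array is admissible by Lemma \ref{L:per} and (\ref{E:gram}). By (\ref{E:gram}) and (\ref{E:word}), $\sigma^\times(L)$ has the same power sums as the right side of (\ref{E:dec}), so they are equal. The largest modulus in that list is $\max|c|^2$, which must be $1$.

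Conversely, let $a_{\mu,1}\oplus\cdots\oplus a_{\mu,n}$ be the Kraus operators provided by Theorem \ref{T:real}, and put $a_\mu=\bigoplus_i\bigoplus_{c\in C_i}c\,a_{\mu,i}$. Then (\ref{E:word}) holds, so these operators define a CP map with nonzero spectrum (\ref{E:dec}). We have $\sum a_\mu a_\mu^*\leq1$, with equality on a summand $W$ for which $|c|=1$. Write $1-\sum a_\mu a_\mu^*=\sum_l v_lv_l^*$ with vectors $v_l\perp W$, choose a unit vector $v\in W$, and adjoin the Kraus operators $v_lv^*$. The resulting map is unital. The new operators send $W$ into $W^\perp$ and annihilate $W^\perp$, while the old ones preserve both subspaces. So every word containing a new operator has trace zero, and the nonzero spectrum is unchanged.
\end{proof}

\section{Completely positive polynomials}\label{S:po}

It is easier to construct maps whose terms act with various time delays, and we now show that nothing is lost by doing so.

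\begin{defn}
A {\em CP polynomial} on a graded space $V$ is an expression $S(z)=zS_1+\cdots+z^mS_m$ in which each $S_k$ is a graded CP map of $\B(V)$. Its {\em determinants} are the polynomials $\det(1-S^{ij}(z))$. It is {\em adapted} to the periods $p_1,\dots,p_n$ if $S_k^{ii}=0$ whenever $p_i\nmid k$.
\end{defn}

\begin{rem}[Elementary properties]\label{R:el}
Let $d_{ij}$ be the determinants of $S$. Since $(S^{ij}(z)x)^*=S^{ji}(\bar z)x^*$, we have $d_{ji}(z)=\overline{d_{ij}(\bar z)}$. If $S$ is adapted, then the Kraus operators of $S_k$ vanish on $V_i$ when $p_i\nmid k$. Hence $S^{ij}(z)$ is a polynomial in $z^{p_{ij}}$, where $p_{ij}$ is the least common multiple of $p_i$ and $p_j$.

CP polynomials on $V$ and $V'$ have a direct sum on $V\oplus V'$, which acts separately on the two diagonal blocks of an operator and annihilates the other two. Its determinants are the products of the corresponding determinants.

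Finally, let $H$ be a positive semidefinite $n\times n$ matrix and let $T$ be a CP map of $\B(W)$. Then $H\circ T:(x_{ij})\mapsto(H_{ij}T(x_{ij}))$ is a graded CP map of $\B(\C^n\otimes W)$, with corners $H_{ij}T$. When $W=\C$ and $T=1$, this is Schur multiplication by $H$.
\end{rem}

\begin{prop}\label{P:lin}
Let $S$ be a CP polynomial such that every $S^{ii}(1)$ is irreducible. Then there is a graded CP map $L$, with irreducible diagonal corners, such that $\det(1-zL^{ij})=\det(1-S^{ij}(z))$ for all $i,j$.
\end{prop}

\begin{proof}
Let $q_k$ be the projection onto the orthogonal complement of the common kernel of the Kraus operators of $S_k,\dots,S_m$. These projections decrease, they commute with the $e_i$, and $S_l(x)=S_l(q_kxq_k)$ for $l\geq k$. Irreducibility implies $q_1=1$. Give $q_1V\oplus\cdots\oplus q_mV$ the induced grading, and let $L$ send an operator with diagonal blocks $x_1,\dots,x_m$ to
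$$
\Big(\sum_kS_k(x_k)\Big)\oplus q_2x_1q_2\oplus\cdots\oplus q_mx_{m-1}q_m.
$$
This is a graded CP map. The part of $1-zL^{ij}$ that acts on all blocks other than $x_1$ is unipotent, and its Schur complement is $1-S^{ij}(z)$. This proves the formula for the determinants.

Let $x$ be a nonzero positive operator in the $i$th diagonal corner, and let $M$ be the invariant subspace generated by its range. Some block $x_k$ is nonzero, hence $y=S_l(x_k)\neq0$ for some $l\geq k$. Since $L^{l-k+1}(x)\geq y\oplus0$, the space $M$ contains the range of $y\oplus0$. For every $y'\geq0$ we have $L^k(y'\oplus0)\geq S_k(y')\oplus0$. It follows that $M$ contains the ranges of all the operators $S(1)^l(y)\oplus0$, and these span $V_i\oplus0$. The $k$th block of $L^{k-1}(e_i\oplus0)$ dominates $q_ke_i$, so $M$ contains each summand $q_kV_i$. Thus $L^{ii}$ is irreducible.
\end{proof}

\section{An approximate realization}\label{S:ap}

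In this section and the next we fix an admissible array, and write $f_{ij}=f_{\Lambda_{ij}}$ and $I_k=\{i:p_i\mid k\}$. A matrix is {\em supported on} $I_k$ if its entries vanish outside $I_k\times I_k$. By (A1), $G_{ii}(k)=0$ for $i\notin I_k$, so (A3) implies that $G(k)$ is supported on $I_k$. Hence $f_{ij}$ is a polynomial in $z^{p_{ij}}$, and $f_{ji}(z)=\overline{f_{ij}(\bar z)}$.

We will construct a CP polynomial whose first few moments are exactly right, and whose later moments are too small in a controlled way.

\begin{prop}\label{P:app}
There are numbers $R>1$, $N\geq1$, and an adapted CP polynomial $S$ with determinants $d_{ij}$, having the following properties.
\begin{enumerate}
\item[(i)] For $t>0$, the map $S^{ii}(t)$ carries every nonzero positive operator on $V_i$ to an invertible one.
\item[(ii)] The zeros of $d_{ij}$ are simple, and none of them is a zero of $f_{ij}$.
\item[(iii)] In the disk $|z|\leq R$, the zeros of $f_{ij}$ all have modulus one, $d_{ij}$ has no zeros for $i\neq j$, and the zeros of $d_{ii}$ are the solutions of $z^{p_i}=t_i^{p_i}$, for some $t_i\in(1,R)$.
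\item[(iv)] Write $1-f_{ij}/d_{ij}=\sum_k\Phi_{ij}(k)z^k$. Then $\Phi(k)=0$ for $k\leq N$. For $k>N$, the matrix $\Phi(k)$ is supported on $I_k$ and is positive definite there. Moreover, $t_i^k\Phi_{ii}(k)$ has a positive limit as $k\to\infty$ through multiples of $p_i$.
\end{enumerate}
\end{prop}

The proof requires three lemmas. The first has no analogue for nonnegative matrices, because of condition (c).

\begin{lem}\label{L:exp}
For every $N\geq1$ there are CP maps $T_1,T_2,\dots$ such that $\det(1-wT_m)\equiv e^{-w}$ modulo $w^{N+1}$, and $\det(1-wT_m)\to e^{-w}$ uniformly on compact subsets of $\C$.
\end{lem}

\begin{proof}
Let $a$ be a diagonal $N\times N$ matrix with $\det(1-wa)=\sum_{l\leq N}(-w)^l/l!$. By (\ref{E:f}), $\tr a=1$ and $\tr a^l=0$ for $2\leq l\leq N$. Put $b=m^{-1}a\otimes1_m$ and $T_m(x)=bxb^*$. Then $\tr T_m^l=m^{2-2l}|\tr a^l|^2$. This equals $1$ for $l=1$, vanishes for $2\leq l\leq N$, and is at most $N^2(\|a\|^2/m)^l$ for $l\geq2$. Both assertions follow from (\ref{E:f}).
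\end{proof}

The second is essentially the monotonicity criterion of Steutel and van Harn \cite{SvH} for discrete self-decomposable distributions.

\begin{lem}\label{L:mon}
Let $0=\nu_0\leq\nu_1\leq\nu_2\leq\cdots\leq1$, and write
$$
F(w)=\exp\Big(-\sum_{l\geq1}\nu_l\frac{w^l}{l}\Big)=1-\sum_{l\geq1}\phi_lw^l.
$$
Then $l\phi_l\geq\nu_l-\nu_{l-1}$ for every $l\geq1$.
\end{lem}

\begin{proof}
We have $F=(1-w)g$, where $g=\exp\sum_l(1-\nu_l)w^l/l$ has nonnegative coefficients and constant term $1$. Now compare coefficients in
$$
-wF'=F\sum_l\nu_lw^l=g\sum_l(\nu_l-\nu_{l-1})w^l.\qedhere
$$
\end{proof}

For $0<b<a\leq1$ and positive integers $p,N$, consider the meromorphic function
\begin{equation}\label{E:U}
U^p_{a,b}(z)=\frac{1-(az)^p}{1-(bz)^p}\exp\Big(\sum_{k\leq N,\ p\mid k}p(a^k-b^k)\frac{z^k}{k}\Big).
\end{equation}
Near the origin it equals $\exp\big(-\sum_{k>N,\,p\mid k}p(a^k-b^k)z^k/k\big)$. Apply Lemma \ref{L:mon} with $w=(az)^p$, taking $\nu_l=1-(b/a)^{pl}$ for $pl>N$ and $\nu_l=0$ otherwise. We find that
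\begin{equation}\label{E:pos}
\text{the coefficient of $z^k$ in $1-U^p_{a,b}$ is}\quad
\begin{cases}>0&\text{if $k>N$ and $p\mid k$,}\\ =0&\text{otherwise.}\end{cases}
\end{equation}

The third lemma puts a CP polynomial in general position.

\begin{lem}\label{L:gen}
Let $S$ be an adapted CP polynomial, and let $K>\deg S$ be divisible by all the $p_i$. There are graded CP maps $\Theta$ of arbitrarily small norm such that $S(z)+z^K\Theta$ has properties {\rm(i)} and {\rm(ii)}.
\end{lem}

\begin{proof}
Let $(E_\mu)$ be the basis of $\bigoplus_i\B(V_i)$ consisting of matrix units, and for a complex matrix $\eta$ put $\Theta(x)=\sum\eta_{\mu\nu}E_\mu xE_\nu^*$. If $\eta\geq\epsilon1>0$, then $\Theta$ is a graded CP map, and $\Theta^{ii}(x)\geq\epsilon\tr(x)e_i$ for $x\geq0$. That gives (i).

As $\eta$ ranges over all complex matrices, $\Theta^{ij}$ ranges over all linear operators on $e_i\B(V)e_j$. Let $q$ be the dimension of this space, and regard
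$$
d(z)=\det(1-S^{ij}(z)-z^K\Theta^{ij})
$$
as a polynomial of formal degree $Kq$. Its leading coefficient, its discriminant, and its values at the zeros of $f_{ij}$ are polynomials in $\eta$. We claim that none of them vanishes identically. This is clear except for the discriminant. For that, take $\Theta^{ij}=\epsilon^{-K}\Delta$ with $\Delta$ invertible and having distinct eigenvalues. As $\epsilon\to0$, $d(\epsilon w)$ tends to $\det(1-w^K\Delta)$, which has $Kq$ simple zeros. The claim follows.

A nonzero complex polynomial in $\eta$ cannot vanish on a nonempty open set of Hermitian matrices. Hence there are arbitrarily small positive definite $\eta$ for which all of these polynomials, for all $i,j$, are nonzero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:app}]
Let $D(k)$ be the diagonal matrix whose $i$th entry is $p_i$ for $i\in I_k$ and $0$ otherwise. The entries of $G(k)-D(k)$ are the power sums of those members of the lists $\Lambda_{ij}$ that lie in the open unit disk. Choose $\gamma\in(0,1)$ larger than the moduli of all such members, and then $N\geq1$ so that
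\begin{equation}\label{E:N}
\|G(k)-D(k)\|\leq\gamma^k,\qquad k>N.
\end{equation}
Fix $\beta$ and $R$ with $1<1/\beta<R<1/\gamma$. Put $H(k)=G(k)$ for $k\leq N$, and
$$
H(k)=G(k)-D(k)+\gamma^kD(k),\qquad k>N.
$$
By (A3) and (\ref{E:N}), every $H(k)$ is positive semidefinite and supported on $I_k$, and $\|H(k)\|=O(\gamma^k)$. With $u_i=U^{p_i}_{1,\beta}$ and $v_i=U^{p_i}_{\beta,\gamma}$, define
$$
h_{ij}(z)=v_i(z)^{\delta_{ij}}\exp\Big(-\sum_{k\geq1}H_{ij}(k)\frac{z^k}{k}\Big),\qquad |z|<1/\gamma.
$$
These functions are holomorphic, and comparing logarithms at the origin gives
\begin{equation}\label{E:fac}
f_{ij}=u_i^{\delta_{ij}}\,h_{ij}.
\end{equation}

We claim that there is a sequence of adapted CP polynomials satisfying (i) and (ii), whose determinants agree with $h_{ij}$ modulo $z^{N+1}$ and converge to $h_{ij}$ uniformly on $|z|\leq R$.

To see this, fix $M>N$ and let $\hat v_i$ be the Taylor polynomial of $v_i$ of degree $M$. By (\ref{E:pos}), Schur multiplication by $\diag(1-\hat v_1(z),\dots,1-\hat v_n(z))$ is an adapted CP polynomial on $\C^n$, with determinants $\hat v_i^{\delta_{ij}}$. Form its direct sum with the adapted CP polynomials
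$$
k^{-1}z^k\,H(k)\circ T_m,\qquad k=1,\dots,M,
$$
where $T_m$ is taken from Lemma \ref{L:exp}. The determinants of the sum are
$$
\hat v_i(z)^{\delta_{ij}}\prod_{k=1}^M\det\big(1-k^{-1}H_{ij}(k)z^kT_m\big).
$$
They agree with $h_{ij}$ modulo $z^{N+1}$. If first $M$ and then $m$ is taken large, they are as close to $h_{ij}$ as we please on $|z|\leq R$. A sufficiently small perturbation as in Lemma \ref{L:gen}, with $K>N$, retains these features and secures (i) and (ii). This proves the claim.

It remains to show that (iii) and (iv) hold far enough out in this sequence. The assertion about $f_{ij}$ follows from $R<1/\gamma$. On $|z|\leq R$, the function $h_{ij}$ has no zeros for $i\neq j$. As a function of $z^{p_i}$, $h_{ii}$ has exactly one zero there, a simple one at $\beta^{-p_i}$. By Rouch\'e's theorem the determinants $d_{ij}$ eventually have the same numbers of zeros. The zero of $d_{ii}$, as a function of $z^{p_i}$, is real because $d_{ii}$ has real coefficients. Thus (iii) holds, and $t_i\to1/\beta$ along the sequence.

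The matrices $\Phi(k)$ are Hermitian and supported on $I_k$, by the symmetries of $f_{ij}$ and $d_{ij}$. They vanish for $k\leq N$, by (\ref{E:fac}) and (\ref{E:pos}). Integration over the circle $|z|=R$ gives, for $k\geq1$ and $i,j\in I_k$,
\begin{equation}\label{E:asy}
\Phi_{ij}(k)=\delta_{ij}\kappa_it_i^{-k}+O(R^{-k}),\qquad
\kappa_i=\frac{p_if_{ii}(t_i)}{t_i\,d_{ii}'(t_i)}.
\end{equation}
The implied constant is bounded along a tail of the sequence, since $h_{ij}$ does not vanish on that circle. By (\ref{E:fac}), $\kappa_i$ converges to $p_i\beta$ times the residue of $u_i$ at $1/\beta$. By (\ref{E:U}), this limit is $\beta^{-p_i}-1$ times a positive number. Since $1/\beta<R$, there is a single $k_0$ such that $\Phi(k)$ is positive definite on $I_k$ for all $k>k_0$, throughout a tail of the sequence.

Finitely many indices $N<k\leq k_0$ remain. For each of them, (\ref{E:fac}) shows that $\Phi(k)$ converges to the diagonal matrix formed from the $k$th coefficients of the functions $1-u_i$. That matrix is positive definite on $I_k$ by (\ref{E:pos}). So (iv) holds for all sufficiently late members of the sequence.
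\end{proof}

\section{Correction by feedback}\label{S:fb}

Let $S$ be as in Proposition \ref{P:app}, acting on the graded space $V$. We have
$$
f_{ij}=d_{ij}\Big(1-\sum_k\Phi_{ij}(k)z^k\Big).
$$
If the series were finite, a direct sum would complete the proof. We now show that its infinite tail can be generated by passing a finite positive signal through $S$ itself. This introduces no new determinant factor, and it cancels the eigenvalues of $S$.

\begin{lem}\label{L:tail}
There is a faithful positive linear functional $\omega$ on $\B(V)$ with the following property. Let $g_{ij}$ be polynomials in $z^{p_{ij}}$ with $g_{ji}(z)=\overline{g_{ij}(\bar z)}$, and let $\Gamma_{ij}(k)$ be the Taylor coefficients of $g_{ij}/d_{ij}$. Suppose that each $t_i^k\Gamma_{ii}(k)$ has a positive limit as $k\to\infty$ through multiples of $p_i$. Then for every sufficiently large $m$ there is a polynomial $\rho(z)=\sum_{k>m}\rho_kz^k$, with positive coefficients $\rho_k\in\B(V)$, such that for all $i,j$
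\begin{equation}\label{E:tail}
\omega\big((1-S^{ij}(z))^{-1}\rho^{ij}(z)\big)=\sum_{k>m}\Gamma_{ij}(k)z^k.
\end{equation}
\end{lem}

\begin{proof}
For $q,y\in\B(V)$, put $\omega(x)=\tr(qx)$ and
$$
b_{ij}(z)=\omega\big(\adj(1-S^{ij}(z))\,y^{ij}\big),
$$
where $\adj$ denotes the adjugate. At a simple zero $\zeta$ of a determinant the adjugate is nonzero. So by (ii), $b_{ij}(\zeta)$ is a nonzero bilinear form in $(q,y)$ for each zero $\zeta$ of $d_{ij}$. We can therefore choose positive invertible $q$ and $y$ such that $b_{ij}$ and $d_{ij}$ are relatively prime for all $i,j$. This fixes $\omega$.

Let $c_{ij}$ be the unique polynomial of degree less than $\deg d_{ij}$ with $c_{ij}b_{ij}\equiv g_{ij}$ modulo $d_{ij}$. By uniqueness it inherits the symmetries of $b_{ij}$, $d_{ij}$ and $g_{ij}$: it is a polynomial in $z^{p_{ij}}$, and $c_{ji}(z)=\overline{c_{ij}(\bar z)}$. Define $Y(z)=\sum_kY_kz^k$ by
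$$
Y^{ij}(z)=c_{ij}(z)(1-S^{ij}(z))^{-1}y^{ij}.
$$
Each $Y_k$ is self-adjoint, and $Y_k^{ij}=0$ unless $i,j\in I_k$. Both $(1-S(z))Y(z)$ and $\omega(Y^{ij}(z))-g_{ij}(z)/d_{ij}(z)$ are polynomials. Hence for all large $k$,
\begin{equation}\label{E:rec}
Y_k=\sum_{l\geq1}S_l(Y_{k-l}),\qquad \omega(Y_k^{ij})=\Gamma_{ij}(k).
\end{equation}

We claim that $Y_k\geq0$ for large $k$. By (ii) and (iii), for $i,j\in I_k$ we have
$$
Y_k^{ij}=\delta_{ij}t_i^{-k}Z_i+O(R^{-k}),
$$
where $Z_i\in\B(V_i)$ is a multiple of the residue of $Y^{ii}$ at $t_i$. Since $(1-S^{ii}(z))Y^{ii}(z)$ has no pole, $S^{ii}(t_i)Z_i=Z_i$. By (\ref{E:rec}) and the hypothesis, $\omega(Z_i)>0$.

The spectral radius of $S^{ii}(t)$ is continuous in $t\geq0$ and vanishes at $t=0$. By (PF) it is an eigenvalue, so by (iii) it cannot equal $1$ for $t<t_i$. Hence the spectral radius of $S^{ii}(t_i)$ is $1$. This map is irreducible by (i), so (PF) and $\omega(Z_i)>0$ show that $Z_i$ is positive and invertible. Since $t_i<R$, the claim follows.

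Take $m>\deg S$ so large that (\ref{E:rec}) and $Y_k\geq0$ hold for all $k>m-\deg S$, and put
$$
\rho(z)=(1-S(z))\sum_{k>m}Y_kz^k.
$$
For $k>m$, the recursion in (\ref{E:rec}) gives $\rho_k=\sum_{l\geq k-m}S_l(Y_{k-l})$. This operator is positive, and it vanishes for $k>m+\deg S$. The second formula of (\ref{E:rec}) gives (\ref{E:tail}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:real}]
By (iv), Lemma \ref{L:tail} applies to $g_{ij}=d_{ij}-f_{ij}$, with $\Gamma=\Phi$. Fix $m\geq1$ and $\rho$ as it provides, and put $P_{ij}(z)=\sum_{k\leq m}\Phi_{ij}(k)z^k$. Grade $\C^n\oplus V$ by the subspaces $\C\oplus V_i$. Let $\tilde S(z)$ send an operator with diagonal blocks $\xi=(\xi_{ij})\in M_n(\C)$ and $x\in\B(V)$ to
$$
\big(P_{ij}(z)\xi_{ij}+z\,\omega(x^{ij})\big)_{i,j}\ \oplus\
\Big(z^{-1}\sum_{i,j}\xi_{ij}\,\rho^{ij}(z)+S(z)x\Big).
$$
We check that this is a CP polynomial. It has no constant term, and Schur multiplication by each $\Phi(k)$ is a graded CP map by (iv). For $v\in V$, let $K_v:\C^n\to V$ send the $i$th basis vector to $e_iv$. These operators respect the gradings. Writing $\rho_k=\sum vv^*$ and $\omega(x)=\sum v'^*xv'$ as finite sums, we have
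$$
\sum_{i,j}\xi_{ij}\rho_k^{ij}=\sum K_v\xi K_v^*,\qquad
(\omega(x^{ij}))_{i,j}=\sum K_{v'}^*xK_{v'}.
$$
So the two remaining terms also have graded CP coefficients.

Taking a Schur complement and using (\ref{E:tail}), we obtain
\begin{align*}
\det(1-\tilde S^{ij}(z))
&=d_{ij}(z)\Big(1-P_{ij}(z)-\omega\big((1-S^{ij}(z))^{-1}\rho^{ij}(z)\big)\Big)\\
&=d_{ij}(z)\Big(1-\sum_k\Phi_{ij}(k)z^k\Big)=f_{ij}(z).
\end{align*}

Next, $\rho^{ii}(1)\neq0$, because $\rho^{ii}$ has positive coefficients and the right side of (\ref{E:tail}) is nonzero for $j=i$. So if $\tilde S^{ii}(1)$ is applied to a nonzero positive operator, the $V_i$-block of the result is nonzero. By (i) and the faithfulness of $\omega$, a second application gives an invertible operator on $\C\oplus V_i$. Hence $\tilde S^{ii}(1)$ is irreducible.

Proposition \ref{P:lin} now provides a graded CP map $L$ with irreducible diagonal corners and $\sigma^\times(L^{ij})=\Lambda_{ij}$. The diagonal corners have spectral radius one. Normalizing each of them makes $L$ unital and replaces every corner by a similar operator.
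\end{proof}

\section{The invertible part of a primitive map}\label{S:jo}

A linear operator $T$ restricts to an invertible operator $T^\times$ on the intersection of the ranges of its powers, and $\sigma^\times(T)$ is the spectrum of $T^\times$. In this section we determine which operators arise in this way from primitive UCP maps. For the corresponding classical question see \cite{BH93}.

\begin{thm}\label{T:jor}
An invertible matrix $J$ is similar to $L^\times$ for some primitive UCP map $L$ iff $J$ is similar to a real matrix and its list of eigenvalues satisfies {\rm(a)} and {\rm(b)}.
\end{thm}

Call two square matrix functions {\em equivalent at} $\zeta$ if, after being enlarged by identity blocks, they differ by left and right factors that are holomorphic and invertible near $\zeta$. A block matrix is equivalent to the Schur complement of any diagonal block that is invertible at $\zeta$. If $1-zT$ and $1-zJ$ are equivalent at $\zeta\neq0$, then $T$ and $J$ have the same Jordan blocks for the eigenvalue $1/\zeta$; this is the uniqueness of the local Smith form \cite{GLR}.

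\begin{proof}[Proof of Theorem \ref{T:jor}]
Necessity follows from Theorem \ref{T:irr}, since $L$ is the complexification of its restriction to the self-adjoint operators.

For sufficiency we may assume that $J=1\oplus J'$ is real, of size $\ell\geq2$. Put $f(z)=\det(1-zJ)$, and apply Proposition \ref{P:app} with $n=p_1=1$, dropping the indices. By (iv) there is $c>0$ with $\Phi(k)\geq ct^{-k}$ for all $k>N$.

Let $\mathcal O$ be the ring of functions with real Taylor coefficients that are holomorphic near the disk $|z|\leq R$. Polynomial interpolation shows that $\mathcal O$ is a Euclidean domain, the size of a function being its number of zeros in the disk. Hence $SL_\ell(\mathcal O)$ is generated by elementary matrices. By (iii), this group contains
$$
A(z)=\det(1-zJ')\oplus(1-zJ')^{-1},
$$
and $A(z)(1-zJ)=\diag(f,1,\dots,1)$. Factor $A$ into elementary matrices, and replace their entries by Taylor polynomials of high degree. For any $\epsilon>0$ this produces $\hat A\in SL_\ell(\mathbb R[z])$ such that
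$$
F(z):=\hat A(z)(1-zJ)=\diag(f,1,\dots,1)+\Delta(z),
$$
where $\Delta$ is divisible by $z^{N+1}$ and has norm at most $\epsilon$ on the disk.

Let $E=\diag(1,0,\dots,0)$. Choose a real matrix $Q$ such that every entry of the idempotent $QEQ^{-1}$ is $1/\ell$, and put
\begin{align*}
\Psi(z)&=Q\big(1-\diag(1/d,1,\dots,1)F\big)Q^{-1}\\
&=(1-f/d)\,QEQ^{-1}-Q\diag(1/d,1,\dots,1)\Delta\,Q^{-1}.
\end{align*}
The Taylor coefficients of $\Psi$ vanish for $k\leq N$. By integration over $|z|=R$, the $k$th coefficient of the last term is at most $C\epsilon t^{-k}$ in norm, with $C$ independent of $\epsilon$ and $k$. So for small $\epsilon$, every entry of the $k$th coefficient of $\Psi$ is at least $ct^{-k}/2\ell$, for all $k>N$.

Only the first row of $Q^{-1}\Psi Q$ can fail to be polynomial, and the first column of $Q$ is a multiple of $\mathbf 1=(1,\dots,1)^{T}$. Hence there are real polynomials $g_1,\dots,g_\ell$ such that every entry in column $s$ of $\Psi$ differs from $g_s/d$ by a polynomial. Each $g_s$ satisfies the hypothesis of Lemma \ref{L:tail}. For a large $m$ we obtain polynomials $\rho_s$ with positive coefficients such that
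$$
\Psi(z)=P(z)+\mathbf 1\cdot\Big(\omega\big((1-S(z))^{-1}\rho_s(z)\big)\Big)_{s=1}^{\ell},
$$
where $P$, the Taylor polynomial of $\Psi$ of degree $m$, has nonnegative coefficients.

Define a CP polynomial $\tilde S$ on $\C^\ell\oplus V$, with trivial grading, as follows. It acts on the diagonal $\xi\in\C^\ell$ of the first block and on the second block $x$ by
$$
(\xi,x)\mapsto\Big(P(z)\xi+z\,\omega(x)\mathbf 1,\ \ z^{-1}\sum_s\xi_s\rho_s(z)+S(z)x\Big),
$$
and it annihilates the remaining entries. As in the proof of Theorem \ref{T:real}, $\tilde S(1)$ is irreducible. The Schur complement of $1-S$ in $1-\tilde S$ is $1-\Psi$, enlarged by an identity block, so $\det(1-\tilde S)=\det F=f$.

Let $L$ be the map obtained from $\tilde S$ by Proposition \ref{P:lin}, and let $\zeta$ be a zero of $f$. By (ii), $d(\zeta)\neq0$. Therefore the functions
$$
1-zL,\qquad 1-\tilde S(z),\qquad 1-\Psi(z),\qquad F(z),\qquad 1-zJ
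$$
are all equivalent at $\zeta$. It follows that $L^\times$ is similar to $J$, and the normalization of $L$ is the required primitive UCP map.
\end{proof}

\section{Examples and further remarks}\label{S:ex}

\subsection{A primitive spectrum that is not classical}
The list
$$
\Lambda=\{1,\ \sqrt{-1/2},\ -\sqrt{-1/2}\}
$$
has $s_1=1$, $s_2=0$ and $s_k\geq3/4$ for $k\geq3$. It is not the nonzero spectrum of any nonnegative matrix, since it violates (c). By Theorem \ref{T:irr}, it is the nonzero spectrum of a primitive quantum channel.

\subsection{A reducible family}
For $0<t<1$, consider
$$
\Lambda_t=\{1,1,-t,-t,-t\}.
$$
Its power sums are nonnegative iff $t\leq2/3$. A nonnegative matrix realizing it has two irreducible blocks of spectral radius one, and one of these receives at least two copies of $-t$. This forces $t\leq1/2$, and for such $t$ a direct sum of a $3\times3$ and a $2\times2$ stochastic matrix realizes $\Lambda_t$. The quantum threshold lies strictly between these values.

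\begin{prop}\label{P:gold}
$\Lambda_t$ is the nonzero spectrum of a UCP map iff $t\leq(\sqrt5-1)/2$.
\end{prop}

\begin{proof}
Consider a decomposition (\ref{E:dec}) of $\Lambda_t$. Each $c\in C_i$ contributes the positive number $|c|^2$, so $|c|=1$. A list $C_i$ with two members would contribute four numbers of modulus one, so each $C_i$ is a singleton $\{c_i\}$. Replacing $\Lambda_{ij}$ by $c_i\bar c_j\Lambda_{ij}$ preserves admissibility, so we may take $c_i=1$. Then $n=2$, and the conjugate lists $\Lambda_{12}$ and $\Lambda_{21}$ are either both empty or both equal to $\{-t\}$.

In the first case, one diagonal list contains at least two copies of $-t$, and (A3) gives $t\leq1/2$. In the second case, up to relabeling,
$$
G(k)=\begin{pmatrix}1+x&x\\ x&1\end{pmatrix},\qquad x=(-t)^k.
$$
This matrix is positive semidefinite iff $1+x-x^2\geq0$, which holds for all $k$ iff $t\leq(\sqrt5-1)/2$. Now apply Theorem \ref{T:gen}.
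\end{proof}

\subsection{The size of a realization}
Wolf and P\'erez-Garc\'ia point out, in the remarks following Theorem 4 of \cite{WP}, that the classical argument for the unboundedness of the required dimension fails for channels. Nevertheless, the dimension cannot be bounded in terms of the length of the list. For $0<\epsilon<1$ and $t=(2-\epsilon)/3$, the list
$$
\{1,\ 1-\epsilon,\ -t,\ -t,\ -t\}
$$
satisfies (a) and (b), so it comes from a primitive UCP map. The UCP maps on a fixed matrix algebra form a compact set. If the dimensions remained bounded along a sequence $\epsilon\to0$, a limit map would realize $\Lambda_{2/3}$, contradicting Proposition \ref{P:gold}.

\subsection{The criterion is finite}
In (\ref{E:dec}) one may multiply $C_i$ by a unimodular scalar and compensate in the array. We can thus assume that $C_i$ contains a positive number $c_i$. Then $c_i^2$, $c_iC_i$ and $c_ic_j\Lambda_{ij}$ all lie in $\Lambda$, so only finitely many decompositions have to be examined. For each of them, (A3) requires that $\Lambda_{ji}=\overline{\Lambda_{ij}}$ and that $\Lambda_{ij}$ be invariant under the $p_i$th roots of unity. Once these symmetries and (A1), (A2) have been checked, (\ref{E:N}) makes (A3) automatic for $k>N$. Finitely many inequalities remain.

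\begin{rem}[Matrix product states]
The numbers $\tr(a_we_i)$, $|w|=k$, are the amplitudes of a translation-invariant matrix product state on a ring of $k$ sites, and (\ref{E:gram}) is the Gram matrix of these $n$ states. Theorem \ref{T:real} and Lemma \ref{L:per} therefore describe all the sequences of norms and overlaps that can occur for inequivalent normalized irreducible tensors. They are exactly the sequences $G(1),G(2),\dots$ of admissible arrays.
\end{rem}

\begin{rem}[What is not covered]
Our constructions make free use of zero eigenvalues, and we have not addressed the inverse eigenvalue problem in a fixed dimension. Nor have we determined which nonzero spectra occur for maps that are both unital and trace preserving.
\end{rem}

\end{document}
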